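\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.08in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Rmk}[Thm]{Remark}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\newcommand{\be}{\mathbf e}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title[Generic weak turbulence on $\T^3$]{Generic weak turbulence below the energy space for the cubic NLS on $\T^3$}
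\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the long-time behavior of the defocusing cubic Schr\"odinger equation on $\T^3$. For every $s\in(\frac12,1)$, that is, for all regularities between the critical space and the energy space, we prove that a dense $G_\delta$ set of data in $H^s$ generates global solutions that are unbounded in $H^s$. This set is invariant under the addition of any function of finite energy. As a consequence, there is a centered Gaussian measure with full support in $H^s$ for which almost every solution is global and unbounded. The main step shows that one sequence of small wave packets destabilizes every finite energy solution. It combines a cascade for the continuous resonant equation with a relative energy estimate that holds for polynomially long times and requires no knowledge of the perturbed solution.
\end{abstract}

\maketitle
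\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We consider the defocusing cubic Schr\"odinger equation
\begin{equation}\label{NLS}
i\partial_tu+\Delta u=|u|^2u,\qquad u|_{t=0}=u_0,
\end{equation}
on $\T^3=(\R/2\pi\Z)^3$. It is the case $\sigma=1$ of the family $i\partial_tu=(-\Delta)^\sigma u+|u|^2u$ studied by Sy and Yu \cite{SY}. The flow conserves the mass and the energy
\[
\|u\|_{L^2}^2,\qquad E(u)=\tfrac12\|\nabla u\|_{L^2}^2+\tfrac14\|u\|_{L^4}^4 ,
\]
and the scaling critical space is $H^{1/2}$. Bourgain \cite{B93} proved that \eqref{NLS} is locally well-posed in $H^s$ for $s>\frac12$ and globally well-posed in $H^1$.

\subsection{Motivation}
Waves on a compact domain cannot escape, and they are expected to exchange mass and energy between distant frequencies forever. The usual test for this weak turbulence is whether
\begin{equation}\label{WT}
\limsup_{|t|\to\infty}\|u(t)\|_{H^s}=\infty .
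\end{equation}
Sy and Yu approach the question through invariant measures. On their ensembles the flow is recurrent and the time averages of $\|u(t)\|_{H^s}^2$ are bounded. They point out that the size of these ensembles is unknown, and they recall the expectation that generic solutions satisfy \eqref{WT}. We confirm this expectation on $\T^3$ for all $\frac12<s<1$.

\subsection{History and related works}
The existence of solutions with \eqref{WT} is one of Bourgain's problems \cite{B00}. He posed it for $s>1$, and unbounded orbits are expected to be abundant for all $s>0$, $s\ne1$; see \cite{Hani}. On $\T^2$, Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} constructed small solutions whose norm grows by any prescribed factor. Hani \cite{Hani} observed that unbounded orbits are generic as soon as such an instability holds near a dense set of data. For $0<s<1$ he proved it near plane waves, and Guardia, Hani, Haus, Maspero and Procesi \cite{GHHMP} proved it near a family of small finite gap tori. The Baire argument was carried out for the integrable Szeg\H o equation by G\'erard and Grellier \cite{GG}. Unbounded orbits on $\R\times\T^d$ were found by Hani, Pausader, Tzvetkov and Visciglia \cite{HPTV}. Recently, Chen constructed unbounded orbits above the energy space for the half-wave equation on $\T$ \cite{Ch1} and for the cubic NLS on $\T^2$ \cite{Ch2}.

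\subsection{Energy conservation as a tool of instability}
A perturbation of frequency $N$ that is small in $H^s$ needs a time of order $N^{2s-1}$ to act on itself. An arbitrary solution cannot be followed for so long, since it may amplify errors exponentially. We therefore make no attempt to follow it. For $s<1$ the perturbation has energy of order $N^{2-2s}\gg1$, so it carries almost all the energy of the perturbed solution. By conservation of energy, a single linear functional of the solution then measures how well the perturbation keeps its shape. We show that this functional hardly feels the low frequencies, whatever they do. The argument is an instance of the relative energy method \cite{Daf}.

\subsection{Main results}

\begin{Thm}\label{thm1}
Let $\frac12<s<1$. There is a dense $G_\delta$ set $\cG\subset H^s(\T^3)$ such that
\begin{enumerate}
\item for every $u_0\in\cG$ the solution of \eqref{NLS} is global, and
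\[
\limsup_{t\to+\infty}\|u(t)\|_{H^s}=\limsup_{t\to-\infty}\|u(t)\|_{H^s}=\infty;
\]
\item if $h\in\cG$, $z\in\C\setminus\{0\}$ and $f\in H^1(\T^3)$, then $zh+f\in\cG$.
\end{enumerate}
\end{Thm}

The second statement says that no perturbation of finite energy, however large, can stop the growth. It has the following probabilistic consequence.

\begin{Cor}\label{cor}
Let $\frac12<s<1$.
\begin{enumerate}
\item There is a centered Gaussian measure $\mu$ with full support in $H^s(\T^3)$ such that $\mu(\cG)=1$.
\item There are arbitrarily small $h\in H^s$ such that the translate by $h$ of every probability measure on $H^1$ is carried by $\cG$.
\end{enumerate}
\end{Cor}

The second part applies in particular to the invariant measures of \cite{SY} on $\T^3$ with $\sigma=1$. Theorem \ref{thm1} is deduced from a uniform instability result.

\begin{Thm}\label{thm2}
Let $\frac12<s<1$, $\delta>0$ and $A,R\ge1$. There are $T_0>0$ and trigonometric polynomials $\varphi_N$ such that the following holds for all large $N$. We have $\|\varphi_N\|_{H^s}<\delta$, and whenever $\|f\|_{H^1}\le A$ and $A^{-1}\le|z|\le A$, the solution of \eqref{NLS} with datum $f+z\varphi_N$ satisfies
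\[
\sup_{0\le t\le T_0N^{2s-1}}\|u(t)\|_{H^s}>R .
\]
\end{Thm}

\begin{Rmk}
Both theorems are false for $s=1$. The data in $\cG$ have infinite energy, and this energy feeds the growth. We prove nothing for $s>1$, where the perturbation no longer dominates the energy. We also prove nothing for $\sigma<1$, where the linear flow is not periodic in time. The measure in Corollary \ref{cor} is not translation invariant in $x$.
\end{Rmk}

\subsection{Comparison with \cite{Hani,GHHMP}}
In these works the unperturbed solution is explicit, the linearized flow around it is diagonalized, and the perturbation lives on finitely many modes. Here the unperturbed solution is arbitrary, which is what the Baire argument requires. Our perturbation is spread over about $N^3$ modes. Its self-interaction is then enhanced by a factor $N$ and becomes stronger than its interaction with the background.

The perturbation follows the continuous resonant equation of \cite{FGH,BGHS}. We prove that this equation has solutions with arbitrarily large growth. To do so we borrow the frequency sets of \cite{CKSTT} and the logarithmic time scale of \cite{HPTV}. In our limit the self-interaction in the toy model of \cite{CKSTT} cancels, and what remains is the Volterra lattice \cite{KvM}.

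\subsection{Organization of the paper}
Section \ref{s:pre} collects the tools, and Section \ref{s:CR} describes the cascade for the continuous resonant equation. The proof of Theorem \ref{thm2} occupies Sections \ref{s:packet}--\ref{s:energy}. Theorem \ref{thm1} and Corollary \ref{cor} are proved in Section \ref{s:Baire}.

\section{Preliminaries}\label{s:pre}

\subsection{Notation}
We fix $s\in(\frac12,1)$ and set
\[
\kappa=\tfrac1{10}\min(1-s,s-\tfrac12),\quad \beta=s-\tfrac12-\kappa,\quad b=s-\tfrac\kappa2,\quad s'=s-\tfrac\kappa4,\quad b'=1-s+\tfrac{3\kappa}8 .
\]
Thus $0<\beta<b-\frac12$, $1-s'<b'<\frac12$ and $b+b'<1$. The number $\eta>0$ is fixed and small compared with $\kappa$, and $C\eta$ denotes an absolute multiple of it. The parameter $N$ is large, $o(\cdot)$ refers to $N\to\infty$, and
\[
\eps=N^{1-2s},\qquad \cE=N^{2-2s},\qquad m_j(k)=\jb{k/N}^{-j}.
\]

The measure on $\T^3$ is normalized, and $(f,g)=\operatorname{Re}\int f\bar g$. For dyadic $K$, $P_K$ is the projection onto $K/2<|k|\le K$, or onto $|k|\le1$ if $K=1$. For $B\subset\Z^3$, $1_B$ also denotes the corresponding Fourier projection. We write $p\in\Z^3\setminus\{0\}$ as $p=d(p)p_*$, with $d(p)\ge1$ an integer and $p_*$ primitive.

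Multiplying $u$ by $e^{2it\|u\|_{L^2}^2}$ changes no spatial norm and turns \eqref{NLS} into
\begin{equation}\label{gNLS}
i\partial_tu+\Delta u=\cN(u,u,u),\qquad \cN(f_1,f_2,f_3)=f_1\bar f_2f_3-f_3\!\int\! f_1\bar f_2-f_1\!\int\! f_3\bar f_2 .
\end{equation}
We abbreviate $\cN(u)=\cN(u,u,u)$. For $\Omega\in2\Z$, let $\Gamma_\Omega$ be the set of $(k_0,k_1,k_2,k_3)\in(\Z^3)^4$ with $k_0-k_1+k_2-k_3=0$, $k_1\neq k_0$, $k_3\ne k_0$, and
\[
|k_0|^2-|k_1|^2+|k_2|^2-|k_3|^2=2(k_1-k_0)\cdot(k_3-k_0)=\Omega .
\]
The Fourier coefficient of $\cN(f_1,f_2,f_3)$ at $k_0$ is the sum of $\hat f_1(k_1)\overline{\hat f_2(k_2)}\hat f_3(k_3)$ over all the $\Gamma_\Omega$, minus the \emph{diagonal term} in which all four frequencies equal $k_0$.

\subsection{$X^{r,b}$ spaces}
For an interval $I$ set
\[
\|f\|_{X^{r,b}(I)}^2=\sum_k\jb k^{2r}\big\|e^{it|k|^2}\hat f(t,k)\big\|_{H^b(I)}^2 ,
\]
where $H^b(I)$ carries the restriction norm. Extending each mode to $\R$ with minimal norm, we can write, on $I$,
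\begin{equation}\label{rep}
f(t)=\int e^{i\lambda t}e^{it\Delta}f^\lambda\,d\lambda,\qquad \int\jb\lambda^\beta\|Pf^\lambda\|_{H^r}\,d\lambda\lesssim\|Pf\|_{X^{r,b}(I)}
\end{equation}
for all $r$ and all Fourier projections $P$. If $\chi\in C_c^\infty(I)$, then $\sum_\Omega|\hat\chi(\Omega+\lambda)|\jb\Omega^\beta\lesssim_\chi\jb\lambda^\beta$. Hence, for functions represented as in \eqref{rep} and apart from the diagonal term,
\begin{equation}\label{transfer}
\Big|\int\chi\,(\cN(f_1,f_2,f_3),f_0)\,dt\Big|\lesssim\int\sup_\Omega\Big(\jb\Omega^{-\beta}\sum_{\Gamma_\Omega}\prod_{j=0}^3|\widehat{f_j^{\lambda_j}}(k_j)|\Big)\prod_{j=0}^3\jb{\lambda_j}^\beta d\lambda_j .
\end{equation}

Killip and Vi\c san \cite{KV} proved that $\|e^{it\Delta}f\|_{L^4([0,2\pi]\times\T^3)}\lesssim K^{1/4}\|f\|_{L^2}$ when $\hat f$ is supported in $|k|\le K$. By Galilean invariance and orthogonality it follows that, for such $f$ and any $g$,
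\begin{equation}\label{bil}
\|e^{it\Delta}f\;e^{it\Delta}g\|_{L^2([0,2\pi]\times\T^3)}\lesssim K^{1/2}\|f\|_{L^2}\|g\|_{L^2}.
\end{equation}
We also use the standard estimate \cite{Gin}, valid for $t_0\in I$ and $|I|\le1$:
\begin{equation}\label{duh}
\|f\|_{X^{r,b}(I)}\lesssim\|f(t_0)\|_{H^r}+|I|^{1-b-b'}\|(i\partial_t+\Delta)f\|_{X^{r,-b'}(I)}.
\end{equation}

\begin{Lem}\label{lem:tri}
For $s'\le r\le1$ and $|I|\le1$,
\begin{equation}\label{tri}
\|\cN(f_1,f_2,f_3)\|_{X^{r,-b'}(I)}\lesssim\sum_{j=1}^3\|f_j\|_{X^{r,b}(I)}\prod_{l\ne j}\|f_l\|_{X^{s',b}(I)} .
\end{equation}
Consequently, if $\|u(t_0)\|_{H^s}\le R$ and $I\ni t_0$ is short enough in terms of $R$, then the solution of \eqref{gNLS} exists on $I$ and $\|u\|_{X^{r,b}(I)}\lesssim\|u(t_0)\|_{H^r}$ for $s'\le r\le1$. The same holds if a Fourier projection is applied to $\cN$.
\end{Lem}

\begin{proof}[Proof of Lemma \ref{lem:tri}]
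The two mean value terms of $\cN$ are bounded in $L^2_tH^r$ by the right side of \eqref{tri}. For the product, extend the $f_j$ with compact support in time and decompose them dyadically, with frequencies $M\ge K\ge\ell$. Pair the product with a function $f_0$.

Two applications of \eqref{bil} bound the pairing by $(K\ell)^{1/2}\|f_0\|_{X^{0,b_1}}$ times the $X^{0,b}$ norms of the three pieces, for any $b_1>\frac12$. If we put the lowest piece in $L^\infty$ instead, the factor becomes $K^{1/2}\ell^{3/2}\|f_0\|_{L^2}\le K\ell\|f_0\|_{L^2}$. Interpolation gives $(K\ell)^{1-b'/(2b_1)}\|f_0\|_{X^{0,b'}}$, and the exponent is less than $s'$ when $b_1$ is close to $\frac12$. The output frequency is $\lesssim M$, and it is $\sim M$ unless $K\sim M$. So the dyadic sum converges to \eqref{tri}. The rest follows from \eqref{duh} by contraction.
\end{proof}

\subsection{Useful counting inequalities}
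The lattice $p^\perp\cap\Z^3$ has covolume $|p_*|$. It has a reduced basis $\be_1,\be_2$, with $1\le|\be_1|\le|\be_2|$ and $|\be_1||\be_2|\sim|p_*|$. Hence, for $r\geq1$,
\begin{equation}\label{plane}
\text{a plane with normal $p$ has $\lesssim r+r^2/|p_*|$ lattice points in any ball of radius $r$.}
\end{equation}

\begin{Lem}\label{lem:count}
Fix one vertex of a quadruple in $\Gamma_\Omega$, and let $k_i,k_j$ be two of the other three. Then $\sum m_4(k_i)m_4(k_j)\lesssim N^4$, uniformly in $\Omega$ and in the fixed vertex. In particular, for $j\ge4$,
\begin{equation}\label{count}
\sum_{\Gamma_\Omega,\ k_0=k}m_j(k_1)m_j(k_2)m_j(k_3)\lesssim_j N^4m_j(k).
\end{equation}
\end{Lem}

\begin{proof}[Proof of Lemma \ref{lem:count}]
One of the two vertices is adjacent to the fixed one and differs from it by some $p\ne0$. Given $p$, the other lies on a plane with normal $p$. Covering $\Z^3$ by balls of radius $N$ and using \eqref{plane}, it suffices to show that $\sum1/|p_*|\lesssim N^2$ over any such ball. The terms with $|p_*|>N$ contribute $\lesssim N^2$. A primitive vector with $|p_*|\le N$ has $\lesssim N/|p_*|$ multiples in the ball, and $\sum_{|p_*|\le N}N/|p_*|^2\lesssim N^2$. For \eqref{count}, note that one of $k_1,k_2,k_3$ has size at least $|k|/3$.
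\end{proof}

\section{Description of the resonant cascade}\label{s:CR}

Let $\cC$ be the space of continuous $g:\R^3\to\C$ such that $\jb\xi^8g(\xi)\to0$ at infinity, with the weighted supremum norm. Put $[g]_s^2=\int|\xi|^{2s}|g|^2d\xi$. The continuous resonant equation is
\begin{equation}\label{CR}
i\partial_\tau g=c_*\cT(g),\qquad \cT(g)(\xi)=\int_{\R^3}\int_{p^\perp}g(\xi+p)\overline{g(\xi+p+q)}g(\xi+q)\,dq\,\frac{dp}{|p|},
\end{equation}
with $c_*=\zeta(2)/\zeta(3)$. The trilinear form behind $\cT$ is bounded on $\cC$, by the argument for \eqref{count}. If $g$ is a solution, so is $zg(|z|^2\tau)$ for every $z\in\C$.

Suppose that $g=\hat f$, with $f$ smooth and decaying enough on $\R^3$. Then $\cT(g)$ is a fixed positive multiple of the Fourier transform of
\begin{equation}\label{phys}
\int_\R e^{-it\Delta}\big(|e^{it\Delta}f|^2e^{it\Delta}f\big)\,dt .
\end{equation}
Indeed, the phase in Fourier variables is $e^{2itp\cdot q}$. After inserting a wide Gaussian in $t$, its integral is an approximation of $\pi\delta(p\cdot q)$.

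\begin{Prop}\label{prop:CR}
For every $A_0>0$ there are $T_*>0$ and a solution $g\in C^1([0,T_*];\cC)$ of \eqref{CR} with $[g(T_*)]_s>A_0[g(0)]_s$.
\end{Prop}

The solution will be a sum of waves that are narrow in $x_3$ and very wide in $(x_1,x_2)$.

\subsection{The frequency set}
The next lemma is a version of the construction in \cite{CKSTT}.

\begin{Lem}\label{lem:set}
For every $A_1>0$ there are $J$ and distinct points $n_j(\sigma)\in\Z^2$, for $1\le j\le J$ and $\sigma\in\{0,1\}^{J-1}$, with the following properties. We write $\Lambda_j=\{n_j(\sigma)\}_\sigma$ and $\Lambda=\bigcup_j\Lambda_j$.
\begin{enumerate}
\item If $\sigma,\sigma'$ differ exactly in the $j$-th digit, then $\{n_j(\sigma),n_j(\sigma')\}$ and $\{n_{j+1}(\sigma),n_{j+1}(\sigma')\}$ are the diagonals of a rectangle.
\item Every right triangle with vertices in $\Lambda$ is part of one of these rectangles.
\item $\sum_{\Lambda_1}|n|^{2s}\ge A_1\sum_{\Lambda_J}\jb n^{2s}$.
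\end{enumerate}
\end{Lem}

\begin{proof}[Proof of Lemma \ref{lem:set}]
Identify $\R^2$ with $\C$. The model points
\[
z_j(\sigma)=\prod_{l<j}(1+i)\sigma_l\,\prod_{l\ge j}i^{\sigma_l}
\]
satisfy (1) with possibly degenerate rectangles, since the diagonals have the form $\{z,iz\}$ and $\{0,(1+i)z\}$. Moreover $\sum_\sigma|z_1|^{2s}=2^{J-1}$ and $\sum_\sigma|z_J|^{2s}=2^{s(J-1)}$. It therefore suffices to find distinct rational points satisfying (1) and (2) arbitrarily close to the model. We then take $J$ large and dilate by a large integer.

Choose $\Lambda_1$ with no right triangle, and add the rectangles one at a time, in increasing order of $j$. Let $\{p,p'\}$ be the next diagonal to be completed, and let $S$ be the circle with this diameter. No earlier rectangle contains both $p$ and $p'$. By (2), no other existing point lies on $S$. We add a point $c\in S$ and its antipode $c'$.

Consider a right triangle formed by $c$ and two old points $\{a,a'\}\ne\{p,p'\}$. It forces $c$ onto a line or onto a circle different from $S$, and this excludes finitely many $c$. The same holds for $c'$. Now consider a right triangle formed by $c$, $c'$ and an old point $a\ne p,p'$. The right angle is not at $a$, because $a\notin S$. So $a$ lies on the tangent at $c$ or at $c'$, which again excludes finitely many $c$. Rational points are dense in $S$, so we can choose an admissible $c$ close to its model position.
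\end{proof}

Consider the system
\begin{equation}\label{ODE}
i\partial_\tau c_n=2\Big(\sum_{n'}|c_{n'}|^2\Big)c_n+\sum c_{n_1}\overline{c_{n_2}}c_{n_3},\qquad n\in\Z^2,
\end{equation}
where the last sum is over the nondegenerate rectangles $(n,n_1,n_2,n_3)$. By Lemma \ref{lem:set}, it has solutions supported on $\Lambda$ of the form
\[
c_n=e^{-2i\tau\sum|c_{n'}|^2}e^{i\pi j/4}\varrho_j(\tau)^{1/2}\qquad(n\in\Lambda_j).
\]
Indeed, the rectangles contribute $2\bar c_j(c_{j+1}^2+c_{j-1}^2)$, where $c_j$ is the common value on $\Lambda_j$. So \eqref{ODE} reduces to the Volterra lattice
\begin{equation}\label{Volt}
\varrho_j'=4\varrho_j(\varrho_{j+1}-\varrho_{j-1}),\qquad \varrho_0=\varrho_{J+1}=0 .
\end{equation}

\begin{Lem}\label{lem:Volt}
For every $\gamma>0$, \eqref{Volt} has a nonnegative solution with $\sum\varrho_j=1$, $\varrho_J(0)>1-\gamma$, and $\varrho_1(\tau_1)>1-\gamma$ for some $\tau_1>0$.
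\end{Lem}

\begin{proof}[Proof of Lemma \ref{lem:Volt}]
We use induction on $J$, the case $J=1$ being trivial. Take a solution on the sites $2,\dots,J$ with $\varrho_J(0)>1-\gamma$ and $\varrho_2(\tau')>1-\gamma$. Move a tiny positive mass to site $1$ at time $0$. By continuity both inequalities persist, so $\sum_{j\ge3}\varrho_j(\tau')<\gamma$. This sum is nonincreasing, since its derivative is $-4\varrho_2\varrho_3$. As $\varrho_1'=4\varrho_1\varrho_2$ and $0<\varrho_1\le1$, the Lipschitz function $\varrho_2$ is integrable, and hence tends to $0$. Therefore $\lim\varrho_1>1-\gamma$.
\end{proof}

\subsection{A logarithmic limit}
Let $L$ be large. For functions $F(\theta,y,x_3)$ on $\T^2\times\R^2\times\R$, set
\[
U_L(t)=\exp\big(it[(\partial_\theta+L^{-1}\partial_y)^2+\partial_{x_3}^2]\big),\qquad
T_L(F)=\frac1{\log L}\int_\R U_L(-t)\big(|U_L(t)F|^2U_L(t)F\big)\,dt .
\]
Write $F=\sum_ne^{in\cdot\theta}F_n$, and let $\hat F_n(y,\xi_3)$ be the unitary Fourier transform of $F_n$ in $x_3$. Let $\Sigma^k$ be the space of $F$ such that all products of at most $k$ of the operators $\partial_\theta,\partial_y,y,\partial_{x_3},x_3$ send $F$ into $L^2$.

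\begin{Lem}\label{lem:log}
For $k\ge20$, the trilinear form of $T_L$ is bounded on $\Sigma^k$, uniformly in $L$. If $F$ is a Schwartz function with finitely many modes $F_n$, then $T_L(F)\to T_\infty(F)$ in $\Sigma^k$ as $L\to\infty$. Here $\widehat{T_\infty(F)}_n(y,\xi_3)$ is the right side of \eqref{ODE} evaluated at $c_n=\hat F_n(y,\xi_3)$.
\end{Lem}

\begin{proof}[Proof of Lemma \ref{lem:log}]
On the mode $n$, the operator $U_L(t)$ is the product of $e^{-it|n|^2}$, the translation of $y$ by $2tn/L$, and $e^{itL^{-2}\Delta_y}e^{it\partial_{x_3}^2}$. The Sobolev and dispersive estimates give
\[
\|U_L(t)F\|_{L^\infty}\lesssim\jb t^{-1/2}\jb{t/L^2}^{-1}\|F\|_{\Sigma^5}.
\]
Conjugation by $U_L(t)$ fixes the derivatives. It turns $x_3$ into $x_3+2it\partial_{x_3}$ and $y$ into $y+2itL^{-1}(\partial_\theta+L^{-1}\partial_y)$. All these operators obey the Leibniz rule on products $u_1\bar u_2u_3$. In each resulting term two factors carry at most $k/2$ operators, and we bound them in $L^\infty$. So the integrand of $T_L$ is $O(\jb t^{-1}\jb{t/L^2}^{-2})$ in $\Sigma^k$, and the integral of this bound is $O(\log L)$. This proves the first claim.

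Since $\Sigma^{k+1}$ embeds compactly in $\Sigma^k$, it suffices to prove the convergence in $L^2$. The regions $|t|\le1$ and $|t|\ge L^2$ contribute $O(1)$ to the integral. For $1\le|t|\le L^2$ we replace $e^{\pm itL^{-2}\Delta_y}$ by the identity, at the cost $O(L^{-2})$ in the integrand. We then use the factorization of $e^{it\partial^2}$ into multiplications by $e^{ix_3^2/4t}$, a dilation and the Fourier transform, as in \cite{HN}. Up to an error $O(t^{-2})$, the contribution of $(n_1,n_2,n_3)$ to the mode $n=n_1-n_2+n_3$ is
\[
\frac{e^{it\Omega}}{2|t|}\,\hat F_{n_1}(y_1,\xi_3)\overline{\hat F_{n_2}(y_2,\xi_3)}\hat F_{n_3}(y_3,\xi_3),\qquad y_j=y+\frac{2t(n-n_j)}L,
\]
where $\Omega=2(n_1-n)\cdot(n_3-n)$.

If $n_1=n_2=n_3$, the integral is $2\log L\,|\hat F_n|^2\hat F_n$. Otherwise the $y_j$ separate, so the product is $O(L/|t|)$ in $L^2$ for $|t|\ge L$. For $|t|\le L$ we may replace $y_j$ by $y$, with an error $O(|t|/L)$ in the product. Finally,
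\[
\int_{1\le|t|\le L}\frac{e^{it\Omega}}{2|t|}\,dt=1_{\Omega=0}\log L+O(1).
\]
Thus $T_L(F)$ converges to the sum over all triples with $\Omega=0$, with the triple $(n,n,n)$ counted twice. This is the right side of \eqref{ODE}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:CR}]
Fix $\rho\in C_c^\infty(\R^2\times(-1,1))$ with $0\le\rho\le1$ and $\rho=1$ on a ball. Take $\Lambda$ from Lemma \ref{lem:set}. By Lemma \ref{lem:Volt}, there is a solution $c$ of \eqref{ODE} with
\[
\sum_\Lambda\jb n^{2s}|c_n(0)|^2\le2\sum_{\Lambda_J}\jb n^{2s},\qquad |c_n(\tau_1)|^2\ge\tfrac12\quad(n\in\Lambda_1).
\]
Then $\hat F^\infty_n=\rho\,c_n(\rho^2\tau)$ defines a Schwartz solution of $i\partial_\tau F=T_\infty(F)$. Let $F^L$ solve $i\partial_\tau F=T_L(F)$ with the same datum. By Lemma \ref{lem:log} and Gronwall's inequality, $F^L$ exists on $[0,\tau_1]$ for large $L$ and converges to $F^\infty$ in $C([0,\tau_1];\Sigma^{20})$.

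For $x=(x',x_3)\in\R^3$ let $\iota F(x)=F(x',x'/L,x_3)$. Then $e^{it\Delta}\iota=\iota U_L(t)$. By \eqref{phys}, the Fourier transform $g$ of $\iota F^L$ solves \eqref{CR} after a linear change of time. It is $C^1$ with values in $\cC$, because $\iota$ maps $\Sigma^{20}$ into $W^{9,1}(\R^3)$. Moreover $\|\iota F\|_{H^1}\lesssim L\|F\|_{\Sigma^3}$. Hence, at each original time $\tau$,
\[
L^{-2}[g]_s^2\longrightarrow\sum_n\iint(|n|^2+\xi_3^2)^s|\hat F_n^\infty(\tau,y,\xi_3)|^2\,dy\,d\xi_3\qquad(L\to\infty).
\]
This limit is $\lesssim\sum_{\Lambda_J}\jb n^{2s}$ at $\tau=0$ and $\gtrsim\sum_{\Lambda_1}|n|^{2s}$ at $\tau=\tau_1$, with constants depending only on $\rho$. We take $A_1$ large, and then $L$ large.
\end{proof}

\section{Proof of Theorem \ref{thm2}: The wave packet}\label{s:packet}

By Proposition \ref{prop:CR} and scaling, we fix a solution of \eqref{CR} with
\begin{equation}\label{choice}
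[g(0)]_s<\delta,\qquad [g(T_*)]_s>2AR .
\end{equation}
Let $\Pi$ be the projection onto $|k|\le N^{1+\eta}$, and define
\[
\varphi_N=N^{-s-3/2}\sum_{|k|\le N^{1+\eta}}g(0,k/N)e^{ik\cdot x}.
\]
Then $\|\varphi_N\|_{H^s}\to[g(0)]_s<\delta$. For $A^{-1}\le|z|\le A$, put $g_z(\tau)=zg(|z|^2\tau)$ and $T=T_*|z|^{-2}\eps^{-1}$. We will prove Theorem \ref{thm2} with $T_0=A^2T_*$. From now on constants may depend on $s,g,A,R$, and all estimates are uniform in $z$.

Let $w$ solve the finite-dimensional equation
\begin{equation}\label{weq}
i\partial_tw+\Delta w=\Pi\cN(w),\qquad w(0)=z\varphi_N .
\end{equation}
It conserves the mass and the energy $E$. Writing $\hat w(t,k)=N^{-s-3/2}e^{-it|k|^2}a_k(t)$, we get
\begin{equation}\label{aeq}
i\partial_ta=\eps\sum_{|\Omega|\lesssim N^{2+2\eta}}e^{i\Omega t}\cT_\Omega(a),\qquad \cT_\Omega(a)_k=N^{-4}\sum_{\Gamma_\Omega,\ k_0=k}a_{k_1}\overline{a_{k_2}}a_{k_3},
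\end{equation}
where the diagonal term is included in $\cT_0$. Let $Z$ be the space of sequences on $|k|\le N^{1+\eta}$ with the norm $\sup|a_k|/m_8(k)$. By \eqref{count}, the trilinear forms $\cT_\Omega$ are bounded on $Z$, uniformly in $\Omega$ and $N$. For $g\in\cC$, let $g^N=(g(k/N))_k\in Z$.

\subsection{The resonant sum}
The following limit is known; see \cite{BGHS}. We include a short proof of the form we need.

\begin{Lem}\label{lem:sum}
We have $\|\cT_0(g^N)-c_*\cT(g)^N\|_Z\to0$, uniformly for $g$ in compact subsets of $\cC$.
\end{Lem}

\begin{proof}[Proof of Lemma \ref{lem:sum}]
By the uniform bounds we may assume that $g$ is fixed and compactly supported. Up to $O(1/N)$,
\[
\cT_0(g^N)_k=N^{-4}\sum_{p\ne0}\ \sum_{q\in p^\perp\cap\Z^3}H(p/N,q/N),
\]
where $H$ is the integrand of \eqref{CR} at $\xi=k/N$. These functions $H$ are equicontinuous and supported in a fixed ball. By \eqref{plane}, the inner sum is $O(N^2/|p_*|)$.

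Let $D$ be large. The vectors $p$ with $d(p)>D$ or $|p|<N/D$ contribute $O(1/D)$. Among the others, those orthogonal to a nonzero lattice vector of length at most $D$ contribute $O_D(1/N)$. For the remaining $p$ we have $|\be_2|\lesssim N/D$. The inner sum is then a Riemann sum, equal to
\[
\frac{N^2}{|p_*|}\Big(\int_{p^\perp}H(p/N,q)\,dq+o_{D\to\infty}(1)\Big).
\]
Now $|p_*|=|p|/d(p)$, and the vectors with $d(p)=d$ are equidistributed with density $d^{-3}/\zeta(3)$. Letting $N\to\infty$ and then $D\to\infty$ gives the factor $\sum_dd^{-2}/\zeta(3)=c_*$.
\end{proof}

\subsection{Averaging}
Let $\cA(I)$ be the space of functions $a(t)=\int e^{i\lambda t}a^\lambda d\lambda$ on $I$, normed by the infimum of $\int\jb\lambda^\beta\|a^\lambda\|_Zd\lambda$.

\begin{Prop}\label{prop:packet}
We have $\sup_{0\le t\le T}\|a(t)-g_z(\eps t)^N\|_Z\to0$. On every interval $I$ of length at most $2\pi$ that meets $[0,T]$,
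\[
\|a\|_{\cA(I)}\lesssim1,\qquad\|\partial_ta\|_{\cA(I)}\lesssim N^{2-2\eta}.
\]
\end{Prop}

\begin{proof}[Proof of Proposition \ref{prop:packet}]
Suppose that $t_0\in I$ and $\|a(t_0)\|_Z\lesssim1$. The scalar function $\int_{t_0}^te^{i(\Omega+\lambda)t'}dt'$ has norm $\lesssim\jb{\Omega+\lambda}^{\beta-1}$ in $\cA(I)$. Uniformly in $\lambda$,
\[
\eps\sum_{|\Omega|\lesssim N^{2+2\eta}}\jb{\Omega+\lambda}^{\beta-1}\lesssim\eps N^{2\beta(1+\eta)}\le N^{-\kappa}.
\]
A contraction argument for \eqref{aeq} therefore gives
\begin{equation}\label{step}
\|a-a(t_0)\|_{\cA(I)}\lesssim N^{-\kappa}.
\end{equation}
Inserting this in \eqref{aeq}, we get $\|\partial_ta\|_{\cA(I)}\lesssim\eps\sum_\Omega\jb\Omega^\beta\lesssim N^{2+2\eta-\kappa}\le N^{2-2\eta}$.

Next integrate \eqref{aeq} over $[t_0,t_0+2\pi]$ and replace $a(t)$ by $a(t_0)$ on the right side. Only $\Omega=0$ survives. The error is controlled by \eqref{step} and by $\sum_\Omega\jb{\Omega+\lambda}^{-1}\lesssim\log N$. Thus, in $Z$,
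\[
a(t_0+2\pi)=a(t_0)-2\pi i\eps\,\cT_0(a(t_0))+O(\eps N^{-\kappa}\log N).
\]
By \eqref{CR} and Lemma \ref{lem:sum}, $g_z(\eps t)^N$ satisfies the same recursion with an error $o(\eps)$. The discrete Gronwall inequality over $O(1/\eps)$ steps, together with \eqref{step}, gives the convergence. It also justifies the bound assumed on $a(t_0)$.
\end{proof}

Put $\psi=\partial_tw$. On every interval $I$ as above, Proposition \ref{prop:packet} provides representations of the form \eqref{rep} with
\begin{equation}\label{flat}
|\widehat{w^\lambda}(k)|\le\nu(\lambda)N^{-s-3/2}m_8(k),\qquad
|\widehat{\psi^\lambda}(k)|\le\nu(\lambda)N^{1/2-s}\big(|k/N|^2+N^{-2\eta}\big)m_8(k),
\end{equation}
where $\int\jb\lambda^\beta\nu\,d\lambda\lesssim1$. In particular,
\begin{equation}\label{wnorm}
\|w(t)\|_{H^r}\lesssim N^{r-s}\quad(0\le r\le1),\qquad\|w(t)\|_{L^4}^4\lesssim\|w(t)\|_{H^{3/4}}^4\lesssim\eps\cE .
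\end{equation}

\section{Proof of Theorem \ref{thm2}: Interaction with the background}\label{s:multi}

\subsection{Good frequencies}
A frequency that is almost orthogonal to a short lattice vector interacts strongly with the background. We discard such frequencies. Let $G$ be the set of $k\in\Z^3$ with $N^{1-\eta}\le|k|\le N^{1+\eta}$ and
\begin{equation}\label{good}
|p|+\big|p\cdot k+\vartheta|p|^2\big|>N^{1-5\eta}|p_*|^{-2}\qquad\text{for all }p\in\Z^3\setminus\{0\},\ \vartheta\in\{0,1\}.
\end{equation}
Let $B=\Z^3\setminus G$.

A vector $p$ can violate \eqref{good} only if $|p|\le N^{1-5\eta}|p_*|^{-2}$. It then confines $p_*\cdot k$ to $\lesssim N^{1-5\eta}|p_*|^{-2}d(p)^{-1}$ values. By \eqref{plane}, each value accounts for $\lesssim N^{2+2\eta}/|p_*|$ points with $|k|\le N^{1+\eta}$. Summing over $d(p)$ and $p_*$, we exclude $\lesssim N^{3-3\eta}\log^2N$ points. Therefore
\begin{equation}\label{bad}
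\sum_{k\in B}m_4(k)=o(N^3).
\end{equation}

\subsection{Trilinear sums}
For $j=1,2,3$ let $f_j\ge0$ be a sequence with $\|f_j\|_{\ell^2}=1$, supported in the dyadic region of $P_{K_j}$. Let $M\ge K\ge\ell$ be the numbers $K_j$ in decreasing order, and set
\[
S_\Omega=\sum_{\Gamma_\Omega,\ k_0\in G}f_1(k_1)f_2(k_2)f_3(k_3).
\]
The sum is empty unless $M\gtrsim N^{1-\eta}$ and $M\lesssim N^{1+\eta}+K$.

\begin{Lem}\label{lem:S}
Suppose that $\max(K_1,K_3)\ge M/16$. Then $S_\Omega=0$ unless $|\Omega|\lesssim MK$, and
\begin{align}
S_\Omega&\lesssim M^{1/2}K\ell\qquad\text{if }K\ell\ge M\log M,\label{S1}\\
S_\Omega&\lesssim M^{1/2+C\eta}(K\ell)^{1/2}(K\ell+|\Omega|)^{1/2}\qquad\text{in all cases.}\label{S2}
\end{align}
Suppose instead that $\max(K_1,K_3)<M/16$. Then $S_\Omega=0$ unless $|\Omega|\sim M^2$, and
\begin{equation}\label{S3}
S_\Omega\lesssim M^{1/2+\eta}K^{3/2}\ell^{1/2}.
\end{equation}
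\end{Lem}

\begin{proof}[Proof of Lemma \ref{lem:S}]
In the first case we may assume that $K_1\ge K_3$. Then $K_1\sim M$, $\max(K_2,K_3)\sim K$ and $\min(K_2,K_3)=\ell$. Write $k_1=k_0+p$ and $k_2=k_3+p$, so that $0<|p|\lesssim K$. We have $\Omega=2p\cdot(k_3-k_0)$, which gives $|\Omega|\lesssim MK$. Set
\[
V(p,\gamma)=\sum_{p\cdot k_3=\gamma}f_3(k_3)f_2(k_3+p).
\]
By \eqref{bil} and Plancherel's identity, $\sum V^2\lesssim\ell$. Let $\vartheta=0$ if $K_3\le K_2$, and $\vartheta=1$ otherwise. On the support of $V$,
\begin{equation}\label{window}
\big|\gamma+\vartheta|p|^2\big|\le|p|\ell .
\end{equation}
Let $\pi(p,\gamma)=\{n\in\Z^3:|n|\le M,\ p\cdot n=\gamma+|p|^2-\Omega/2\}$. Then
\begin{equation}\label{Spi}
S_\Omega\le\sum_{p,\gamma}V(p,\gamma)\sum_{n\in\pi(p,\gamma)}f_1(n),
\end{equation}
where we keep only those $(p,\gamma)$ for which $p\cdot k_0=\gamma-\Omega/2$ for some $k_0\in G$.

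\emph{Step 1: proof of \eqref{S1}.} By \eqref{plane}, $|\pi(p,\gamma)|\lesssim M^2/|p_*|$. Two applications of the Cauchy--Schwarz inequality give
\[
S_\Omega^2\lesssim\ell M^2\sup_{|n|\sim M}\sum_{p\in\mathcal P(n)}\frac1{|p_*|},
\]
where $\mathcal P(n)$ is the set of $p$ with $0<|p|\lesssim K$ and $|p\cdot n-(1-\vartheta)|p|^2+\Omega/2|\le|p|\ell$.

For $1\le d\lesssim Q\lesssim K$, the number of $p\in\mathcal P(n)\cap d\Z^3$ with $|p|\sim Q$ is
\begin{equation}\label{slab}
\lesssim(Q/d)^2\big(1+Q\ell/(Md)\big).
\end{equation}
Indeed, if $\vartheta=1$ or $Q\ll M$, the function $p\cdot n-(1-\vartheta)|p|^2$ has derivative of size $M$ in one coordinate direction. We then count along lines in that direction. If $\vartheta=0$ and $Q\sim M$, the points lie in a spherical shell. Each of its $\lesssim M/d$ horizontal sections is an annulus of area $\lesssim M\ell$ and perimeter $\lesssim M$. Such an annulus contains $\lesssim M\ell/d^2+M/d$ points, and \eqref{slab} follows.

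Multiply \eqref{slab} by $d/Q$ and sum over $d$ and over dyadic $Q$. This gives
\[
S_\Omega^2\lesssim\ell M^2\big(K\log M+K^2\ell/M\big),
\]
which implies \eqref{S1}.

\emph{Step 2: proof of \eqref{S2}.} Fix an integer $d$ and a dyadic $h$ with $dh\lesssim K$. Let $S^{d,h}$ be the part of \eqref{Spi} with $d(p)=d$ and $|p_*|\sim h$, and let $V^{d,h}$ be the corresponding part of $V$. Duality in $f_1$ and Schur's test give
\[
(S^{d,h})^2\le\Big\|\sum V^{d,h}(p,\gamma)1_{\pi(p,\gamma)}\Big\|_{\ell^2}^2\le\|V^{d,h}\|_{\ell^2}^2\,\max_{p,\gamma}\sum_{p',\gamma'}|\pi(p,\gamma)\cap\pi(p',\gamma')| .
\]
For fixed $p'$, the sets $\pi(p',\gamma')$ are disjoint. By \eqref{window}, $p'\cdot n$ ranges over an interval of length $\lesssim K\ell$ on their union. Taking differences of points $n$, we bound the last sum by the number $\mathfrak n$ of pairs $(x,q)\in\Z^3\times\Z^3$ with
\[
p\cdot x=0,\qquad|x|\le2M,\qquad|q|\lesssim h,\qquad|q\cdot x|\lesssim W:=K\ell/d .
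\]
Note that $W\gtrsim h$.

Write $x=x_1\be_1+x_2\be_2$ and $y_j=q\cdot\be_j$. Then $|x_j|\lesssim M/|\be_j|$, $|y_j|\lesssim h|\be_j|$ and $|x_1y_1+x_2y_2|\lesssim W$. The map $q\mapsto(y_1,y_2)$ has kernel $\Z p_*$, so its fibers have bounded size. The product $x_jy_j$ is $O(Mh)$. By the divisor bound, it takes each nonzero value $\lesssim M^\eta$ times. It takes the value zero $\lesssim M/|\be_j|+h|\be_j|\lesssim Mh$ times. Hence
\[
\mathfrak n\lesssim M^{1+2\eta}hW+\prod_{j=1,2}\Big(\frac M{|\be_j|}+h|\be_j|\Big)\lesssim M^{1+2\eta}hW+\frac{M^2}h .
\]
Summing over $d\lesssim K/h$ with the Cauchy--Schwarz inequality, we obtain
\[
\Big(\sum_dS^{d,h}\Big)^2\lesssim\ell\Big(M^{1+2\eta}K^2\ell+\frac{M^2K}{h^2}\Big).
\]

If this class is not empty, then \eqref{window} gives $|p|+|p\cdot k_0+\vartheta|p|^2|\lesssim K\ell+|\Omega|$ for some $k_0\in G$. By \eqref{good}, $h^{-2}\lesssim N^{5\eta-1}(K\ell+|\Omega|)$. Since $M\lesssim N^{1+\eta}+K$, it follows that $M/h^2\lesssim N^{6\eta}(K\ell+|\Omega|)$. Summing over $h$ proves \eqref{S2}.

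\emph{Step 3: proof of \eqref{S3}.} Now $K_2=M$ and $|k_0|\sim M$, while $k_1,k_3$ are much smaller. So $|\Omega|\sim M^2$. Group $(k_1,k_3)$ according to $p=k_1+k_3$ and $\gamma=|k_1|^2+|k_3|^2$. By \eqref{bil}, the resulting function of $(p,\gamma)$ has $\ell^2$ norm $\lesssim\ell^{1/2}$. Given $(p,\gamma)$, the lattice point $2k_2-p$ lies on a sphere of radius $\lesssim M$ centered at $0$. Such a sphere has $\lesssim M^{1+\eta}$ lattice points. There are $\lesssim K^3$ values of $p$, and for each of them the spheres are disjoint. The Cauchy--Schwarz inequality gives $S_\Omega^2\lesssim\ell K^3M^{1+\eta}$.
\end{proof}

\subsection{Nonlinear estimates}
Let $I$ be an interval of length at most $1$ that meets $[0,T]$. Let $\chi\in C_c^\infty(I)$ be a translate of a fixed function. Define
\[
\|f\|_*=\|f\|_{X^{s,b}(I)}+\cE^{-1/2}\|f\|_{X^{1,b}(I)},\qquad
\tn f=\sum_K\min(1,N/K)^{1/6}K\|P_Kf\|_{X^{0,b}(I)} .
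\]
Then
\begin{equation}\label{env}
\|P_Kf\|_{X^{0,b}(I)}\lesssim\min(K^{-s},N^{1-s}K^{-1})\|f\|_*,\qquad\tn f\lesssim\cE^{1/2}\|f\|_* .
\end{equation}

\begin{Prop}\label{prop:key}
If $\|f_j\|_*\lesssim1$ for $j=1,2,3$, then
\[
\Big|\int\chi\,(\cN(f_1,f_2,f_3),1_G\psi)\,dt\Big|\lesssim N^{-s}\tn{f_1}\,\tn{f_2}\,\tn{f_3}+o(\eps\cE).
\]
\end{Prop}

\begin{proof}[Proof of Proposition \ref{prop:key}]
By \eqref{flat}, for $k_0\in G$ with $|k_0|\lesssim M$ we have
\[
|\widehat{\psi^\lambda}(k_0)|\lesssim\nu(\lambda)N^{1/2-s}\min(1,M/N)^2 .
\]
The diagonal term is $\lesssim N^{1/2-4s+C\eta}$, which is $o(\eps\cE)$ because $\eps\cE=N^{3-4s}$. For the other terms we decompose dyadically and use \eqref{transfer}. A triple $(K_1,K_2,K_3)$ contributes at most a constant times
\[
N^{1/2-s}\min(1,M/N)^2\,\sup_\Omega\big(\jb\Omega^{-\beta}S_\Omega\big)\prod_{j=1}^3\|P_{K_j}f_j\|_{X^{0,b}},
\]
where $S_\Omega$ stands for the bound of Lemma \ref{lem:S}.

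When \eqref{S1} applies, this is at most
\[
N^{-s}\min(1,N/M)^{1/2}\prod_jK_j\|P_{K_j}f_j\|_{X^{0,b}} .
\]
The sum over such triples is $\lesssim N^{-s}\prod_j\tn{f_j}$.

Next suppose that $\max(K_1,K_3)\ge M/16$ and $K\ell<M\log M$. By \eqref{S2} and $|\Omega|\lesssim MK$,
\[
\jb\Omega^{-\beta}S_\Omega\lesssim M^{1/2+C\eta}\big(K\ell+(K\ell)^{1/2}(MK)^{1/2-\beta}\big).
\]
If $M\lesssim N^{1+\eta}$, then \eqref{env} bounds the contribution by
\begin{equation}\label{err}
N^{1-2s+C\eta}\big((K\ell)^{1-s}+N^{1/2-\beta}K^{1-s-\beta}\big)\lesssim N^{1-2s+C\eta}\big(N^{1/2-\beta}+N^{3/2-s-2\beta}\big).
\end{equation}
There are $O(\log^3N)$ such triples. If $M\gg N^{1+\eta}$, then $K\sim M$ and $\ell\lesssim\log M$. By \eqref{env}, the contribution is $\lesssim N^{5/2-3s}M^{C\eta}(M^{-1/2}+M^{-2\beta})$. Its sum over $M\ge N$ is again bounded by the right side of \eqref{err}.

Finally, when \eqref{S3} applies we have $N^{1-\eta}\lesssim M\lesssim N^{1+\eta}$ and $|\Omega|\sim M^2$. The contribution is $\lesssim N^{1-2s+C\eta}N^{-2\beta}K^{3/2-s}$, which also satisfies \eqref{err}.

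It remains to compare exponents. We have $\frac12-\beta=1-s+\kappa$ and $\frac32-s-2\beta=\frac52-3s+2\kappa$. Both are smaller than $2-2s-\kappa$. So the right side of \eqref{err} is $\lesssim\eps\cE N^{C\eta-\kappa}$, and $\eta\ll\kappa$.
\end{proof}

The linearization of $\cN$ at $w$ is the real-linear operator
\[
\cL f=\cN(f,w,w)+\cN(w,f,w)+\cN(w,w,f).
\]
It is the Hessian of $\frac14\|w\|_{L^4}^4-\frac12\|w\|_{L^2}^4$, so it is symmetric for $(\cdot,\cdot)$.

\begin{Prop}\label{prop:comm}
If $\|f\|_{X^{s,b}(I)}\lesssim1$, then $\int\chi\,(f,\cL1_B\psi-1_B\cL\psi)\,dt=o(\eps\cE)$.
\end{Prop}

\begin{proof}[Proof of Proposition \ref{prop:comm}]
Set
\[
r(k)=N^{-4}\sum_{\Gamma_\Omega,\ k_0=k}m_6(k_1)m_6(k_2)m_6(k_3)\sum_{j=0}^31_B(k_j),
\]
with the diagonal term included when $\Omega=0$. By \eqref{transfer}, \eqref{flat} and the Cauchy--Schwarz inequality, the integral is
\[
\lesssim N^{3/2-3s}\sup_\Omega\Big(\sum_k\jb k^{-2s}r(k)^2\Big)^{1/2}.
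\]
By \eqref{count}, $r\lesssim1$. Apply Lemma \ref{lem:count} with the vertex in $B$ as the fixed one. Together with \eqref{bad}, this gives $\sum r=o(N^3)$, uniformly in $\Omega$. Splitting the sum at $|k|=cN$ with $c$ small, we get $\sum\jb k^{-2s}r^2=o(N^{3-2s})$. So the integral is $o(N^{3-4s})$.
\end{proof}

\section{End of the proof of Theorem \ref{thm2}: The relative energy}\label{s:energy}

Suppose that Theorem \ref{thm2} fails. Then, along a sequence $N\to\infty$, there are admissible $f=f_N$ and $z=z_N$ such that the solution $u$ of \eqref{gNLS} with datum $f+z\varphi_N$ satisfies
\begin{equation}\label{hyp}
\sup_{0\le t\le T}\|u(t)\|_{H^s}\le R .
\end{equation}
Put $v=u-w$, so that $v(0)=f$. We will show that $\|v(T)\|_{H^1}^2=o(\cE)$.

\subsection{Energy and local bounds}
By \eqref{wnorm} and $\|f\|_{H^1}\le A$, we have $2E(u(0))=\|\nabla w(0)\|_{L^2}^2+o(\cE)$. The energy of $u$ is conserved, and its potential part is nonnegative. The energy of $w$ is conserved, and its potential part is $o(\cE)$. Therefore $\|\nabla u(t)\|_{L^2}^2\le\|\nabla w(t)\|_{L^2}^2+o(\cE)$. Since the masses are bounded, expanding $u=w+v$ gives
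\[
\|v(t)\|_{H^1}^2\le2(v,\Delta w)+o(\cE),\qquad\|v(t)\|_{H^1}^2\lesssim\cE .
\]

Define
\[
Y(t)=-2(v,i1_G\psi)=2(v,1_G\Delta w)-2(v,1_G\cN(w)).
\]
By \eqref{flat} and \eqref{bad}, $\|1_Bw\|_{H^1}=o(\cE^{1/2})$. By the bound on $\partial_ta$, $\|\Pi\cN(w)\|_{H^{-1}}=o(\cE^{1/2})$. Hence
\begin{equation}\label{coer}
\|v(t)\|_{H^1}^2\le Y(t)+o(\cE),\qquad|Y(t)|\lesssim\cE^{1/2}\|v(t)\|_{H^1}.
\end{equation}

Let $\tau_0>0$ be a small constant, and let $I_n=[(n-1)\tau_0,(n+1)\tau_0]$ for $0\le n\le T/\tau_0$. Each $I_n$ meets $[0,T]$. By Lemma \ref{lem:tri}, \eqref{hyp} and \eqref{wnorm}, we have on each $I_n$
\begin{equation}\label{loc}
\|u\|_*+\|w\|_*+\|v\|_*\lesssim1,\qquad\|w\|_{X^{s',b}}\lesssim N^{s'-s},
\end{equation}
with constants independent of $\tau_0$.

\begin{Lem}\label{lem:v}
If $\tau_0$ is small enough, then for all $n$ and all $t_0\in I_n$,
\[
\|v\|_{X^{1,b}(I_n)}\lesssim\|v(t_0)\|_{H^1}+o(\cE^{1/2}).
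\]
\end{Lem}

\begin{proof}[Proof of Lemma \ref{lem:v}]
We have $(i\partial_t+\Delta)v=\cN(w+v)-\Pi\cN(w)$, and we apply \eqref{duh}. By \eqref{tri} and \eqref{loc}, the term $\cN(v)$ can be absorbed when $\tau_0$ is small. It remains to show that every term containing $w$ is $o(\cE^{1/2})$ in $X^{1,-b'}$. If $w$ appears at least twice, this follows from \eqref{tri} and \eqref{loc}.

Suppose that $w$ appears once, and fix a large $D$. The part in which a factor $v$ has frequency above $D$ is $\lesssim(D^{s'-s}+N^{s'-s})\cE^{1/2}$, again by \eqref{tri}. In the remaining part, fix the two frequencies of the factors $v$, and use \eqref{rep} and \eqref{flat}. Let $k$ be the frequency of $w$. The modes $k\in B$ contribute $o(\cE^{1/2})$ by \eqref{bad}.

For $k\in G$ there is no diagonal term, and we claim that $|\Omega|\ge N^{1/2}$. If $w$ is in the middle slot, then $|\Omega|\sim|k|^2$. Otherwise $\Omega=2p\cdot k+O(D^2)$ with $0<|p|\le2D$, and the claim follows from \eqref{good}. Now
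\[
\|e^{i(\Omega+\lambda)t}\|_{H^{-b'}(I_n)}\lesssim\jb{\Omega+\lambda}^{-b'}\lesssim\jb\lambda^\beta|\Omega|^{-\min(\beta,b')}.
\]
So these modes also contribute $o(\cE^{1/2})$. Let $N\to\infty$, and then $D\to\infty$.
\end{proof}

Set
\[
x_n=\cE^{-1}\|v\|_{X^{1,b}(I_n)}^2\lesssim1,\qquad\Phi(x)=x\log(2+1/x).
\]
The function $\Phi$ is increasing. We claim that, on $I_n$,
\begin{equation}\label{log}
\tn v^2\lesssim\cE\,\Phi(x_n).
\end{equation}
For $x_n\ge1$ this follows from \eqref{env}. Otherwise put $K_*=Nx_n^{1/(2-2s)}$. By the bound in $X^{s,b}$, the frequencies $K\le K_*$ contribute $\lesssim K_*^{1-s}=(x_n\cE)^{1/2}$ to $\tn v$. By the Cauchy--Schwarz inequality, the others contribute $\lesssim(x_n\cE)^{1/2}(1+\log(N/K_*))^{1/2}$. This proves \eqref{log}.

\subsection{Evolution of the relative energy}
Let $\mathcal R=\cN(w+v)-\cN(w)-\cL v$. This is the sum of the terms that contain $v$ at least twice. Since $1_G\Pi=1_G$,
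\[
1_G\partial_tv=i1_G(\Delta v-\cL v-\mathcal R),\qquad 1_G\partial_t\psi=i1_G(\Delta\psi-\cL\psi).
\]
Using the symmetry of $\cL$, we find
\[
Y'=2(\mathcal R,1_G\psi)-2(v,\cL1_B\psi-1_B\cL\psi).
\]

Take a partition of unity $\chi_n(t)=\chi(t/\tau_0-n)$, where $\chi\in C_c^\infty(-1,1)$ increases on $[-1,0]$ and decreases on $[0,1]$. Note that $N^{-s}\cE^{3/2}=\eps\cE$. Propositions \ref{prop:key} and \ref{prop:comm}, together with \eqref{env}, \eqref{loc} and \eqref{log}, give
\[
\Big|\int\chi_nY'\,dt\Big|\lesssim N^{-s}\cE^{1/2}\tn v^2+o(\eps\cE)\lesssim\eps\cE\big(\Phi(x_n)+o(1)\big),
\]
uniformly in $n$.

Sum over $0\le n\le j$, where $j+1\le T/\tau_0\lesssim1/\eps$, and integrate by parts. The sum of the integrals equals an average of $Y$ over $[j\tau_0,(j+1)\tau_0]$ minus an average of $Y$ over $[-\tau_0,0]$. Since $\|v(0)\|_{H^1}\le A$, Lemma \ref{lem:v} gives $x_0=o(1)$. By \eqref{coer}, the second average is therefore $o(\cE)$. Choose a time $t_0\in I_{j+1}$ at which $Y$ does not exceed the first average. Then \eqref{coer} and Lemma \ref{lem:v} give
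\[
x_{j+1}\le o(1)+C\eps\sum_{n=0}^j\Phi(x_n).
\]
By induction, $x_j\le X(\eps j)$, where $X'=C\Phi(X)$ and $X(0)=o(1)$. Since $\int_0^1dx/\Phi(x)=\infty$, the function $X$ is $o(1)$ on bounded intervals. Thus $\max_jx_j=o(1)$, and in particular $\|v(T)\|_{H^1}=o(N^{1-s})$.

\subsection{Conclusion}
For fixed $c>0$, the part of $v(T)$ with frequencies $|k|>cN$ has $H^s$ norm $\lesssim(cN)^{s-1}\|v(T)\|_{H^1}=o(1)$. By Proposition \ref{prop:packet},
\[
\liminf_{N\to\infty}\|u(T)\|_{H^s}^2\ge A^{-2}\int_{|\xi|>c}|\xi|^{2s}|g(T_*,\xi)|^2\,d\xi .
\]
By \eqref{choice}, the right side exceeds $R^2$ when $c$ is small. This contradicts \eqref{hyp} and proves Theorem \ref{thm2}. \qed

\section{Proof of Theorem \ref{thm1}}\label{s:Baire}

For $n\ge1$, let $\mathcal U_n$ be the set of data in $H^s$ whose solution exists on $[0,n]$ and has $H^s$ norm greater than $n$ at some positive time of its lifespan. This set is open by local well-posedness. The set
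\[
\mathcal K_n=\{(z,f):n^{-1}\le|z|\le n,\ \|f\|_{H^1}\le n\}
\]
is compact in $\C\times H^s$. Hence
\[
\mathcal O_n=\{h\in H^s:zh+f\in\mathcal U_n\text{ for all }(z,f)\in\mathcal K_n\}
\]
is open.

It is also dense. Let $h_0$ be smooth and $\delta>0$. Apply Theorem \ref{thm2} with $R=n$ and $A=n+n\|h_0\|_{H^1}$. For $(z,f)\in\mathcal K_n$, the datum
\[
z(h_0+\varphi_N)+f=(f+zh_0)+z\varphi_N
\]
has finite energy, so its solution is global. For large $N$, the $H^s$ norm of this solution exceeds $n$ at some positive time. Thus $h_0+\varphi_N\in\mathcal O_n$.

By Baire's theorem, $\cG^+=\bigcap_n\mathcal O_n$ is a dense $G_\delta$ set. It consists exactly of those $h$ such that every datum $zh+f$, with $z\ne0$ and $f\in H^1$, generates a solution that is global and unbounded in $H^s$ for positive times. So $\cG^+$ has the invariance in (2). Complex conjugation reverses time, and we take $\cG=\{h\in\cG^+:\bar h\in\cG^+\}$. \qed

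\begin{proof}[Proof of Corollary \ref{cor}]
Fix $h\in\cG$. Let $\omega$ and $\omega_k$, $k\in\Z^3$, be independent standard complex Gaussian variables. Let $\mu$ be the law of
\[
\omega h+\sum_k\jb k^{-3}\omega_ke^{ik\cdot x}.
\]
This is a centered Gaussian measure with full support in $H^s$. Almost surely $\omega\ne0$ and the series belongs to $H^1$, so $\mu(\cG)=1$. The second statement holds because $\cG$ is dense and $h+H^1\subset\cG$ for every $h\in\cG$.
\end{proof}

\end{document}
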